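\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Linear-Size Spectral Sparsifiers\\ in Deterministic Nearly Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct spectral sparsifiers of optimal size deterministically in nearly logarithmic space. The input is an undirected graph on $n$ vertices with arbitrary positive weights, written in $N$ bits, and any $\eps\in(0,1)$. The output is a reweighted subgraph with $O(n/\eps^2)$ edges whose Laplacian is within a factor $1\pm\eps$ of the original one. The space used is $\log N\cdot(\log\log N)^{O(1)}$, independently of $\eps$ and of the weights. In comparable space, Doron, Murtagh, Vadhan and Zuckerman obtained $n^{1+o(1)}/\eps^2$ edges for polynomially bounded weights. They asked whether $O(n\log n/\eps^2)$ edges are possible, and whether $O(n/\eps^2)$ edges are possible even with randomness. We answer both questions.

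The proof has two main parts: a matrix sampler with a nearly logarithmic seed and no logarithmic loss in its leading term, and a partial coloring algorithm that needs only $(\log\log N)^{O(1)}$ adaptive rounds.
\end{abstract}

\section{Introduction}

A weighted graph $H$ is an \emph{$\eps$-spectral sparsifier} of a weighted graph $G$ if it has few edges and the two Laplacians satisfy
\[
(1-\eps)L_G\preceq L_H\preceq(1+\eps)L_G .
\]
Such an $H$ preserves the cuts, effective resistances and Laplacian eigenvalues of $G$, and can replace $G$ in many algorithms. This paper is about the memory that a deterministic algorithm needs in order to find $H$. We show that nearly logarithmic space suffices for the best possible number of edges.

\subsection{Background}

The notion is due to Spielman and Teng \cite{ST11}. Spielman and Srivastava \cite{SS11} obtained $O(n\log n/\eps^2)$ edges by sampling according to effective resistances. Batson, Spielman and Srivastava \cite{BSS12} reached the optimal bound $O(n/\eps^2)$ with an algorithm that adds one edge at a time. Reis and Rothvoss \cite{RR20} derived the same bound from repeated partial colorings, an approach developed further in \cite{JRT24,LWZ25}. These linear-size constructions keep a large state through a long sequence of adaptive steps.

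The closest earlier work is that of Doron, Murtagh, Vadhan and Zuckerman \cite{DMVZ20}, who analyzed effective resistance sampling under $k$-wise independence.

\begin{theorem}[\cite{DMVZ20}]\label{thm:dmvz}
Let $G$ be a connected graph of bitlength $N$ whose largest and smallest weights have ratio $w$, and let $k\le\log n$ be even. An $\eps$-spectral sparsifier of $G$ with $O(n^{1+2/k}\log n/\eps^2)$ edges can be computed deterministically in space $O(k\log(Nw)+\log(Nw)\log\log(Nw))$.
\end{theorem}

To get $n\cdot\mathrm{polylog}(n)$ edges from Theorem~\ref{thm:dmvz} one needs nearly $\log^2n$ space, and the same paper shows that the tradeoff is inherent to arbitrary $k$-wise independent sampling. Putterman, Vadhan and Zaripov \cite{PVZ26} later studied such sampling for combinatorial properties. Marcussen, Pyne and Rubinfeld \cite{MPR26} obtained $O(n\log n/\eps^2)$ edges in \emph{catalytic} logspace, where a polynomially long auxiliary tape is available. A proof of $\mathsf{L}=\mathsf{BPL}$ has recently been announced \cite{Ope26}. We do not use it. It also does not directly produce a sparsifier, because checking a random sample requires reading the sample many times.

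\subsection{Main Result}

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an undirected graph $G$ on $n$ vertices with positive rational weights and $\eps\in(0,1)$, outputs a reweighted subgraph $H$ with $O(n/\eps^2)$ edges such that $(1-\eps)L_G\preceq L_H\preceq(1+\eps)L_G$. It uses space $\log N\cdot(\log\log N)^{O(1)}$, where $N$ is the bitlength of the input.
\end{theorem}

This settles both questions about undirected graphs that were left open in \cite{DMVZ20}, and it removes the dependence on the weight ratio. As far as we know, no deterministic algorithm in this space was known even for $n\cdot\mathrm{polylog}(n)$ edges and constant $\eps$, and no randomized one for $O(n/\eps^2)$ edges.

\subsection{Techniques}

We can afford $(\log\log N)^{O(1)}$ adaptive rounds. Each round may do well-conditioned linear algebra and search over seeds of nearly logarithmic length.

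\paragraph{A matrix sampler.}
In Section~\ref{sec:sampler} we alternately average and subsample a family of matrices, using more independence as the family shrinks. This is the gradually increasing independence method of \cite{KMN11,CRSW13,GKM18}. Earlier matrix samplers appear in \cite{XZ25,CW26}. We need two additional properties. First, limited independence must cost only a polylogarithmic factor on the size of a single summand. Second, subsampling must preserve a parameter $\kappa$ that certifies the absence of the usual $\sqrt{\log n}$ factor in matrix concentration. That phenomenon was identified in \cite{BBvH23} and derandomized in polynomial time in \cite{WLZ26}. The sampler alone gives $n\cdot2^{O((\log\log N)^2)}/\eps^2$ edges.

\paragraph{Partial coloring.}
To go further, we perturb the weights of edges of leverage at most $\delta$ by constant factors, at spectral cost $O(\sqrt\delta)$. For very small $\delta$ the sampler does this in one round, after we damp the top directions of the covariance as in \cite{BJM23}. For larger $\delta$, a random perturbation does create outlying eigenvalues. We show that they are confined to a small, computable set of edges, using the localization of electrical flows \cite{SRS18}. Away from this set we run a short walk guided by a potential in the spirit of \cite{BSS12}. At the end we remove the set with a slowly varying cutoff. This is done in Section~\ref{sec:coloring}.

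\paragraph{Reaching linear size.}
Starting from the crude sparsifier, $O((\log\log N)^2)$ partial colorings concentrate nearly all the leverage on $O(n/\eps^2)$ edges. One more call to the sampler handles the rest (Section~\ref{sec:algorithm}).

\subsection{Open Problems}

We do not reach space $O(\log N)$. The exponent of $\log\log N$ in our bound is a large constant that we have not optimized, so for constant $k$ and polynomially bounded weights Theorem~\ref{thm:dmvz} uses less space. Our time bound is $N^{(\log\log N)^{O(1)}}$. Linear-size sparsification in logspace remains open, as does the question of \cite{DMVZ20} about Eulerian digraphs.

\section{Preliminaries}

Logarithms are base $2$, $N$ is sufficiently large, and
\[
\ell=\lceil\log\log N\rceil,\qquad \Gamma=2^{4\ell^2}.
\]
The letter $C$ denotes absolute constants. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $|X|$ for the entrywise absolute value. For a set $S$, $\one_S$ is its indicator vector and $I_S$ is the coordinate projection onto $S$. For a vector $x$, $D_x$ is the diagonal matrix with diagonal $x$. Norm bounds for a non-symmetric $X$ are obtained from its dilation $\left(\begin{smallmatrix}0&X\\X^\top&0\end{smallmatrix}\right)$.

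\subsection{Graphs and Transfer Currents}

Until Appendix~\ref{app:weights}, graphs are connected, may have parallel edges, have at most $N$ edges and $N$ vertices, and have weights in $[N^{-O(1)},N^{O(1)}]$. For an edge $e=(a,b)\in E$, let $v_e=\sqrt{w_e}\,L^{+/2}(\one_a-\one_b)$. The matrix $\Pi_{ef}=\langle v_e,v_f\rangle$ is an orthogonal projection of rank $n-1$, and $\Pi_{ee}$ is the \emph{leverage} of $e$. Put
\[
\A(x)=\Pi D_x\Pi\qquad(x\in\R^E).
\]
Multiplying each weight $w_e$ by $1+x_e$ changes the Laplacian by a factor within $1\pm\|\A(x)\|$.

\begin{theorem}[\cite{SRS18}]\label{thm:srs}
For every weighted graph on $n$ vertices, $\|\,|\Pi|\,\|=O(\log^2n)$.
\end{theorem}

Splitting an edge into parallel edges does not change this norm.

\subsection{Small Space}

By \emph{small space} we mean space $\log N\cdot\ell^{O(1)}$, and a \emph{short seed} has that length. A composition of $\ell^{O(1)}$ small-space maps, all with outputs of length $N^{O(1)}$, runs in small space. Arithmetic and matrix multiplication are in logspace \cite{HAB02}, so repeated squaring computes matrix powers with exponent $2^{\ell^{O(1)}}$ in small space. In particular, the norm of a symmetric matrix can be estimated within a factor $2$ from the trace of a power.

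\begin{theorem}[\cite{MRSV17}; {\cite[Lemma 5.4]{DMVZ20}}]\label{thm:solver}
For a connected graph of bitlength $N$ and weight ratio $w$, a $(1\pm\gamma)$-spectral approximation of $L^+$ can be computed deterministically in space $O(\log(Nw)\log\log(Nw/\gamma))$.
\end{theorem}

So we can compute $\Pi$ to $(\log N)^{O(1)}$ bits, and we do all arithmetic to such precision. Apart from comparisons with thresholds, our subroutines amplify errors by at most $2^{(\log N)^{O(1)}}$. Comparisons are made on the computed values, and the proofs tolerate a small relative error in each threshold. We therefore describe the algorithms in exact arithmetic.

\subsection{Pseudorandom Generators}

We use three generators. Each can be evaluated in space linear in its seed length.
\begin{enumerate}
\item[(G1)] A sequence of $M$ uniform, $k$-wise independent samples from a set of size $2^b$ needs $O(k(b+\log M))$ seed bits.
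\item[(G2)] A $\gamma$-biased string $\beta\in\{0,1\}^M$ needs $O(\log(M/\gamma))$ seed bits \cite{AGHP92}. Each assignment to any subset of its bits has probability within $\gamma$ of uniform. If $\alpha$ is an independent uniform string, then $|\E f(\alpha)g(\alpha\oplus\beta)-\E f\,\E g|\le\gamma\|f\|_\infty\|g\|_\infty$ for all $f,g$.
\item[(G3)] With $O(\log(M/\gamma)(\log\log(M/\gamma))^2)$ seed bits one can generate $h\in\{\pm1\}^M$ such that, for every $a\in\R^M$, $\E\exp(\mathrm{i}\langle a,h\rangle)$ is within $\gamma$ of its value for uniform signs \cite[Theorem 1.1]{GKM18}. For the space needed to evaluate this generator, see \cite{JW21}.
\end{enumerate}

\subsection{Moment Inequalities}

Let $Y$ be a random symmetric $n\times n$ matrix on a finite probability space $\Omega$. Define
\[
\sigma(Y)^2=\|\E Y^2\|,\qquad v(Y)^2=\max_{\|Z\|_F=1}\E\langle Y,Z\rangle^2,\qquad \kappa(Y)=\|\cK\|,
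\]
where $\cK$ is the self-adjoint operator on $L^2(\Omega;\R^n)$ given by $(\cK f)(\alpha)=\E_\omega Y(\omega)Y(\alpha)f(\omega)$. The next three statements are proved in Appendix~\ref{app:proofs}.

\begin{claim}\label{clm:params}
The numbers $\sigma^2,v^2,\kappa$ depend only on $\E[Y\otimes Y]$, scale linearly with it, and do not increase when $Y$ is centered. Moreover, $\kappa\le\min\{\sigma^2,v^2\}$.
\end{claim}

\begin{lemma}\label{lem:fock}
Let $S=\sum_iY_i$, where the $Y_i$ are independent, centered and symmetric, with $\|Y_i\|\le R$. For an integer $q\ge1$, let $\gamma_q=2\sqrt{\sigma(S)^2+q\kappa(S)}+qR$. Then for every vector $u$,
\[
\E\|S^qu\|^2\le\gamma_q^{2q-2}\,\E\|Su\|^2\le\gamma_q^{2q}\|u\|^2 .
\]
If each $Y_i$ is a uniform sign times a fixed matrix, the term $qR$ may be omitted.
\end{lemma}

Bounding a random matrix through creation and annihilation operators in this way is the method of Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW26}. We claim no novelty for Lemma~\ref{lem:fock}. It gives $\E\Tr S^{2q}\le n\gamma_q^{2q}$, and this consequence needs only $2q$-wise independence.

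\begin{lemma}\label{lem:rosenthal}
Let $Y_1,\dots,Y_s$ be $2k$-wise independent, centered, symmetric $n\times n$ matrices with $\|Y_i\|\le R$ and $\|\sum_i\E Y_i^2\|\le\sigma^2$. For $t\ge1$, with probability at least $1-2nt^{-2k}$,
\[
\Big\|\sum_iY_i\Big\|\le Ck^2(R+t\sigma).
\]
\end{lemma}

The point of Lemma~\ref{lem:rosenthal} is that $t$ does not multiply $R$.

\section{Matrix Sampling with a Short Seed}\label{sec:sampler}

In this section, finite sets and lists carry the uniform distribution, and their sizes are powers of two.

\begin{theorem}\label{thm:sampler}
Let $|\Omega|,M\le N^2$, with $M$ a power of two. From a seed of length $O(\ell^2\log N)$ one can compute $\omega_1,\dots,\omega_M\in\Omega$ in small space, with the following guarantee. For every centered symmetric matrix function $Y$ on $\Omega$, of dimension at most $N^2$ and with $\|Y\|\le R$, with probability at least $3/4$,
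\[
\Big\|\sum_{i=1}^MY(\omega_i)\Big\|\le C\Big(\sigma(Y)\sqrt M+\sqrt{\kappa(Y)M\log N}+\Gamma R\Big).
\]
\end{theorem}

\subsection{Thinning a Family}

\begin{lemma}\label{lem:thin}
Let $|\Omega|\le N^{O(1)}$ and $\eta\le1/\log N$. From $O(\ell\log N)$ seed bits one can generate a list of at most $\eta^{-20}$ elements of $\Omega$, a random entry of which is uniform on $\Omega$, such that the following holds. If $Y$ is a symmetric matrix function of dimension $N^{O(1)}$ with $\|Y\|\le R$, then with probability at least $1-1/N$ its restriction $\hat Y$ to the list satisfies
\[
\|\E\hat Y-\E Y\|\le\eta R,\qquad \sigma(\hat Y)^2\le\sigma(Y)^2+\eta R^2,\qquad \kappa(\hat Y)\le\kappa(Y)+\sqrt{2\eta}\,R^2 .
\]
\end{lemma}

\begin{proof}
Start with the list $\Omega$. While its length $m$ exceeds $\eta^{-20}$, replace it by $2^{\lceil(\log m)/2\rceil}$ samples from it that are $2k$-wise independent, where $k=\lceil c\log N/\log m\rceil$ for a large constant $c$. There are $O(\ell)$ steps, each using $O(\log N)$ bits. Apply Lemma~\ref{lem:fock} with $\kappa\le\sigma^2$, and then Markov's inequality. One step moves the mean by at most $5kRm^{-1/4}\cdot m^{1/20}=O(\eta^3R)$, except with probability $N^{O(1)}m^{-k/10}$. Hence the first inequality holds simultaneously for any prescribed $N^{O(1)}$ matrix functions. Taking $Y^2$ as one of them gives the second.

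For the third, let $K(\alpha,\omega)=Y(\omega)Y(\alpha)$ be the kernel of $\cK$. Define $J_\omega:\R^n\to L^2(\Omega;\R^n)$ by $J_\omega u=K(\cdot,\omega)u$. Then $\|J_\omega\|\le R^2$, $\E_\omega J_\omega J_\omega^*=\cK^2$, and $\cK^2$ has kernel $J_\alpha^*J_\beta$. Include among the prescribed functions $\omega\mapsto J_\omega J_\omega^*$ and, for all $\alpha,\beta\in\Omega$, $\omega\mapsto K(\alpha,\omega)K(\omega,\beta)$.

Let $\hat\cK$ be the operator associated with $\hat Y$. Every block of the kernel of $\hat\cK^2$ is then within $\eta R^4$ of $J_\alpha^*J_\beta$. The operator on the list with kernel $J_\alpha^*J_\beta$ has the same norm as the list average of $J_\omega J_\omega^*$, which is at most $\|\cK\|^2+\eta R^4$. So $\|\hat\cK\|^2\le\|\cK\|^2+2\eta R^4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sampler}}

If $M<\Gamma$, the triangle inequality suffices. Otherwise rescale so that $\sigma(Y)\le1$ and $R\le\sqrt M/\Gamma$. We must then bound $M^{-1/2}\|\sum_i Y(\omega_i)\|$ by $C(1+\sqrt{\kappa(Y)\log N})$.

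Let $S_0=M$, and let $S_{t+1}=2^{\lceil(\log S_t)/2\rceil}$ as long as $S_t\ge\Gamma^7$. This sequence has at most $\ell$ steps. At stage $t$ we have a list $\Omega_t$ of at most $S_t^{120}$ \emph{blocks}, each a tuple of $M/S_t$ points of $\Omega$. For a block $b$ write
\[
\sqrt{S_t/M}\,\sum_{\omega\in b}Y(\omega)=Y_t(b)+\mu_t,
\]
where $Y_t$ is centered on $\Omega_t$. With $\zeta_t=(t+1)/\log N$, we maintain
\begin{equation}\label{eq:inv}
\sqrt{S_t}\,\|\mu_t\|\le\zeta_t,\quad \sigma(Y_t)^2\le1+\zeta_t,\quad \kappa(Y_t)\le\kappa(Y)+\zeta_t,\quad \|Y_t\|\le R_t:=\frac{2\sqrt{S_t}\log^{3t}N}{\Gamma}.
\end{equation}
Note that $R_t\le\sqrt{S_t}/\log N$. Thinning $\Omega$ with $\eta=S_0^{-6}$ gives $\Omega_0$.

To pass from $t$ to $t+1$, put $s=S_t/S_{t+1}$ and $k=\lceil1300\log N/\log S_t\rceil\le\log N$. Let $\Omega'$ be the set of seeds for $2k$-wise independent samples $b_1,\dots,b_s\in\Omega_t$, so that $|\Omega'|\le N^{O(1)}$. Each seed represents the concatenation of its $s$ blocks. The function $Y'=s^{-1/2}\sum_jY_t(b_j)$ is centered and has the same second moments as $Y_t$. The offset becomes $\sqrt s\,\mu_t$, which leaves the first quantity in \eqref{eq:inv} unchanged.

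Since $S_t\ge\Gamma^7$, we have $S_t^{1/10}\le R_t/\sqrt s$. Lemma~\ref{lem:rosenthal}, with deviation parameter $S_t^{1/10}$, now gives
\[
\|Y'\|\le Ck^2R_t/\sqrt s\le R_{t+1}/2
\]
outside a set of density at most $N^{-250}$ in $\Omega'$. For the analysis, replace $Y'$ by zero on that set. As $\|Y'\|\le N^2$ everywhere, this changes its mean, $\sigma^2$ and $\kappa$ by at most $N^{-100}$.

Obtain $\Omega_{t+1}$ by thinning $\Omega'$ with $\eta=S_{t+1}^{-6}$. The new list has at most $N^{240}$ entries, so it misses the exceptional set with probability at least $1-N^{-10}$. Lemma~\ref{lem:thin}, followed by centering, gives \eqref{eq:inv} for $t+1$.

At the last stage, $S_t<\Gamma^7$. Let $q=\lceil2\log N\rceil$, and output the concatenation of $S_t$ blocks drawn $2q$-wise independently from $\Omega_t$. This takes $O(\ell^2\log N)$ bits. By Lemma~\ref{lem:fock} and Markov's inequality, with probability at least $1-1/N$ the normalized sum has norm at most
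\[
\zeta_t+4\sqrt{\sigma(Y_t)^2+q\kappa(Y_t)}+2qR_t/\sqrt{S_t}\le C\big(1+\sqrt{\kappa(Y)\log N}\big).
\]
The total failure probability is $O(\ell/N)$. An output point is computed by following its index back through the $O(\ell^2)$ applications of (G1). \qed

\subsection{A Crude Sparsifier}

\begin{lemma}\label{lem:crude}
Let $F\subseteq E$ have total leverage at most $\tau$, and let $M\ge1$. In small space one can compute $x$ supported on $F$ such that
\[
\|\A(x)\|\le C\Gamma\big(\sqrt{\tau/M}+\tau/M\big).
\]
For at most $M$ edges of $F$ we have $1+x_e\ge1/N$, and for the others $1+x_e=0$.
\end{lemma}

\begin{proof}
If $M\ge|F|$, take $x=0$. Otherwise round $M$ down to a power of two. Let $\Omega$ contain $k_e=\lceil|F|\Pi_{ee}/\tau\rceil$ copies of each $e\in F$, padded with dummies to a power of two that is at most $4|F|$. Put $Z=(|\Omega|/k_e)\A(\one_e)$ on a copy of $e$, and $Z=0$ on a dummy. Then $0\preceq Z\preceq4\tau I$ and $\E Z=\A(\one_F)\preceq I$. So $Y=Z-\E Z$ has $R\le4\tau$ and $\kappa\le\sigma^2\le4\tau$.

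The average of $Y$ over $M$ samples is $\A(x)$, where $1+x_e$ is $|\Omega|/(k_eM)$ times the number of sampled copies of $e$. Try all seeds in Theorem~\ref{thm:sampler} and keep one with the smallest estimated norm.
\end{proof}

\section{Partial Coloring in Small Space}\label{sec:coloring}

\begin{theorem}\label{thm:coloring}
There is an absolute constant $c>0$ such that the following holds. Given $\delta\le1$ and a set $F$ of edges, each of leverage at most $\delta$, one can compute in small space a vector $x$ supported on $F$ with all $x_e\ge-1/2$ and
\[
\|\A(x)\|\le C\sqrt\delta,\qquad\sum_{e\in F}\sqrt{1+x_e}\le(1-c)|F| .
\]
\end{theorem}

These conditions can be checked in small space, up to constant factors in $c$ and $C$. It therefore suffices to give a small-space procedure with a short seed that succeeds with positive probability.

\subsection{Damping the Covariance}

Let $U\subseteq F$. If a random vector satisfies $\E xx^\top\preceq I_U$, then
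\begin{equation}\label{eq:var}
\E\A(x)^2\preceq\sum_{e\in U}\Pi_{ee}\,\A(\one_e)\preceq\delta I .
\end{equation}
Let $Q=(\Pi_{ef}^2)_{e,f\in U}$, so that $\|\A(x)\|_F^2=x^\top Qx$ for $x$ supported on $U$. This matrix is positive semidefinite and has row sums at most $\delta$. For an integer $s\ge1$, define
\[
\Phi=(I_U-Q/\delta)^s,\qquad\Psi=I_U-\Phi .
\]
Then $0\preceq\Phi\preceq I_U$, $\Psi\preceq sQ/\delta$, and $\Phi Q\Phi$ is dominated by both $Q$ and $(\delta/s)I$. Consequently
\begin{equation}\label{eq:filter}
\|\A(\Phi x)\|_F^2\le\frac\delta s\|x\|^2,\qquad\|\A(\Phi\one_e)\|\le\delta,\qquad|\Psi_{ef}|\le s\delta,\qquad\sum_f\Psi_{ef}^2\le s\delta .
\end{equation}

\subsection{Very Small Leverage}

Suppose $\delta<2^{-\ell^3}$. If $|F|=1$, take $x=-\one_F/2$. Otherwise choose $U\subseteq F$ whose size $2M\ge|F|/2$ is a power of two, and let $s=\lceil\log N\rceil$. For uniform $\omega\in U$, the vector $g_\omega=2\one_\omega-\one_U/M$ is centered, $\|g_\omega\|_1\le4$, and $M\,\E gg^\top\preceq2I_U$. By \eqref{eq:var} and \eqref{eq:filter}:
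\begin{itemize}
\item $\A(\Phi g)$ has $M\sigma^2\le2\delta$, $M\kappa\le2\delta/s$ and $R\le4\delta$;
\item $D_{\Psi g}$ has $M\kappa\le M\sigma^2\le2s\delta$ and $R\le4s\delta$.
\end{itemize}
Apply Theorem~\ref{thm:sampler} to both functions with the same seed, and put $h=\sum_{i\le M}g_{\omega_i}$. With probability at least $1/2$, $\|\A(\Phi h)\|\le C\sqrt\delta$ and $\|\Psi h\|_\infty=o(1)$.

The entries of $h$ on $U$ are at least $-1$ and sum to zero, and at least half of them equal $-1$. Take $x=\Phi h/4$, which is within $o(1)$ of $h/4$ in each coordinate. We have $\sqrt{1+t}\le1+t/2$, with a gap larger than $0.008$ at $t=-1/4$. This proves Theorem~\ref{thm:coloring} in this case.

\subsection{Neighborhoods of a Set of Edges}

For the rest of the section, $\delta\ge2^{-\ell^3}$. Fix
\[
k=\ell^4,\qquad J=4\ell^3,\qquad\Lambda=\log^3N,\qquad\Delta=(4\Lambda)^{\ell^{15}},\qquad\xi=\Delta^{-10}.
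\]
We write $\negl$ for any quantity of size $2^{-\Omega(\ell^4)}$. It remains so after multiplication by a fixed power of $1/\delta$, $2^J$ or $\log N$.

Let $\bar\Pi=I+|\Pi|$. By Theorem~\ref{thm:srs}, $\|\bar\Pi\|\le\Lambda$. We build weights by the Rubio de Francia iteration $\mathcal R=\sum_{j\ge0}(\bar\Pi/2\Lambda)^j$. For a nonnegative vector $u$, we have $\|\mathcal Ru\|\le2\|u\|$ and, entrywise, $u\le\mathcal Ru$ and $\bar\Pi\mathcal Ru\le2\Lambda\mathcal Ru$. Define
\[
\rho=\mathcal R(\one_F+N^{-1}\one_E),\qquad\mu(B)=\sum_{e\in B}\rho_e^2,\qquad B[i]=\{e:(\mathcal RI_B\rho)_e\ge\xi^i\rho_e\}\quad(i\ge0).
\]
The sets $B[i]$ contain $B$ and increase with both $B$ and $i$. Also
\begin{equation}\label{eq:measure}
\mu(E)\le16|F|,\qquad|B\cap F|\le\mu(B),\qquad\mu(B[i])\le4\xi^{-2i}\mu(B).
\end{equation}
Write $\|X\|_{B,i}=\|I_{B[i]^c}XI_{B[i]^c}\|$ for the norm of $X$ away from $B$.

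Call $X$ \emph{local} if $|X|\le(2\bar\Pi)^{\ell^{15}}$ entrywise. Consider a polynomial of degree at most $\ell^{11}$, with coefficients of total size $2^{O(\ell^{11})}$, in $\Pi$ and in diagonal matrices with entries of size $2^{O(\ell^3)}$. Every such polynomial is local, and every matrix that we call local below has this form.

\begin{lemma}\label{lem:local}
If $X$ is local, then $\|X\|\le\Delta$ and $\|I_{B[i]}XI_{B[i+1]^c}\|\le\Delta^{-4}$. If $z=\frac1r\sum_{j=1}^r\one_{B[i+j]^c}$, then $\|D_z\Pi-\Pi D_z\|\le2/r+4\Delta^{-4}$.
\end{lemma}

\begin{proof}
The bound on $\|X\|$ is immediate. Let $u=\mathcal RI_B\rho$. Both $|X|$ and its transpose map $\rho$ below $\Delta\rho$ and $u$ below $\Delta u$. So for $e\notin B[i+1]$,
\[
\sum_{f\in B[i]}|X_{fe}|\rho_f\le\xi^{-i}\Delta u_e\le\xi\Delta\rho_e .
\]
The Schur test with weights $\rho$ gives the bound $\sqrt\xi\,\Delta=\Delta^{-4}$.

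Write $B_j=B[i+j]$. The commutator is the average over $j$ of $I_{B_j^c}\Pi I_{B_j}$ minus its transpose. Each $I_{B_j^c}\Pi I_{B_j}$ is within $2\Delta^{-4}$ of $I_{B_{j+1}\setminus B_j}\Pi I_{B_j\setminus B_{j-1}}$. These blocks occupy disjoint rows and disjoint columns, so their sum has norm at most $1$.
\end{proof}

\subsection{Adding a Pseudorandom Vector}

Let $p=\ell^{20}\log N$ and $\Xi=2^{\ell^{40}\log N}$.

\begin{definition}
An \emph{ideal vector} on $U$ has the form $\bar x=Vh$, where $h$ consists of independent uniform signs and $VV^\top\preceq I_U$. A random vector $x$ supported on $U$ \emph{imitates} $\bar x$ \emph{given} a random variable $\alpha$ if
\[
|\E f_\alpha(x)-\E f_\alpha(\bar x)|\le1/\Xi
\]
for every polynomial $f_\alpha(x)=\sum_\gamma c_\gamma(\alpha)x^\gamma$ of degree at most $p$ with $\sum_\gamma\max_\alpha|c_\gamma(\alpha)|\le\Xi$. Here $\bar x$ is independent of $\alpha$. We omit $\alpha$ when it is constant.
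\end{definition}

The polynomials we use are traces or diagonal entries of products of $O(p)$ factors, each local or equal to $D_x$. Their coefficients total at most $N\Delta^{O(p)}\le\Xi$. The moment bounds we transfer are all at least $2^{-O(kp)}$, which is much larger than $1/\Xi$.

The next lemma says that a fresh vector barely interacts with large eigenvalues that are spread over many edges. In it, the entries of $x$ and $y$ and the number $\lambda$ have size $2^{O(\ell^3)}$.

\begin{lemma}\label{lem:merge}
Let $8\le a\le2J^2$ be an integer, $\lambda\ge\sqrt\delta$, $0<\eta\le1$ and $i\ge0$. Let the vector $y$ and the set $B$ be functions of $\alpha$, and let $x$ imitate an ideal vector on $U\subseteq F$ given $\alpha$. With probability at least $1-1/N$, the following holds for all $B'\supseteq B$ and all $\lambda'$. If
\begin{enumerate}
\item $\|\A(y)\|_{B,i}\le\lambda$,
\item $\|\A(y)^{2k}\one_e\|\le(\lambda/\sqrt{10a})^{2k}$ for all $e\in U\setminus B$, and
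\item $\|\A(\eta x)\|_{B',i}\le\lambda'$,
\end{enumerate}
then
\[
\|\A(y+\eta x)\|_{B',i+2}\le\lambda+\max_{0\le\beta\le1}\Big\{12\eta\sqrt\delta\,\beta-\big((1-\sqrt{2/a})\lambda-\lambda'\big)\beta^2\Big\}+\negl .
\]
\end{lemma}

\begin{proof}
For $|t|\le1$ let $\phi(t)=\Pr[\mathrm{Bin}(ak,t^2)\ge k]$. This is an even polynomial of degree at most $2ak$, with coefficients of total size at most $3^{ak}$. It satisfies $0\le\phi(t)\le\min\{1,(3at^2)^k\}$. By the Chernoff bound, $1-\phi(t)\le\exp(-k/4)$ when $t^2\ge2/a$. Hence
\begin{equation}\label{eq:phi}
|t|\le1-(1-\sqrt{2/a})(1-\phi(t))^2+\negl\qquad(|t|\le1).
\end{equation}
Let $A=I_{B[i]^c}\A(y)I_{B[i]^c}$ and $S=B[i+1]^c$. Put $P=\phi(A/\lambda)$ if conditions 1 and 2 hold, and $P=0$ otherwise. Then $P$ is a local function of $\alpha$, and $0\preceq P\preceq I$.

\emph{The relevant columns of $P\Pi$ are small.} Let $e\in U\cap S$, and assume conditions 1 and 2. Remove the projections from $(A/\lambda)^{2k}\Pi\one_e$ one at a time, starting from the right. By Lemma~\ref{lem:local}, each removal costs at most $\Delta^{-3}$. Condition 2 then gives
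\[
\|P\Pi\one_e\|\le(3a)^k\big((10a)^{-k}+4k\Delta^{-3}\big)\le\tau:=2^{-k}.
\]

\emph{The interaction with $x$ is small.} Let $Z=P\A(I_Sx)$. First fix $\alpha$ and replace $x$ by the ideal vector. The dilation of $Z$ has $\sigma^2\le\delta$ by \eqref{eq:var}. It has $v^2\le2\tau^2$, because $\|P\A(I_Sg)\|_F^2\le\tau^2\|g\|^2$ for $g$ supported on $U$. The symmetric matrix $ZP$ has $\kappa\le\sigma^2\le\tau^2$. Apply Lemma~\ref{lem:fock} with $q=\lceil2\log N\rceil$, transfer the two trace moments to $x$, and use Markov's inequality. With probability at least $1-1/N$,
\[
\|Z\|\le6\sqrt\delta,\qquad\|ZP\|=\negl .
\]

\emph{The quadratic form.} Assume this event and conditions 1--3. Let $u$ be a unit vector supported on $B'[i+2]^c$, and let $A'=I_{B'[i]^c}\A(\eta x)I_{B'[i]^c}$. Then $u^\top\A(y+\eta x)u=u^\top Au+u^\top A'u$. Put $\beta=\|u-Pu\|\le1$. By \eqref{eq:phi},
\[
|u^\top Au|\le\lambda-(1-\sqrt{2/a})\lambda\beta^2+\negl .
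\]
By Lemma~\ref{lem:local}, both $Pu$ and $\Pi Pu$ have norm at most $\Delta^{-4}$ on $B'[i+1]$, a set containing $B'[i]$ and $S^c$. So, up to negligible errors, $A'Pu=\eta I_{B'[i]^c}Z^\top u$ and $(Pu)^\top A'Pu=\eta u^\top ZPu$. Expanding $u=Pu+(u-Pu)$ gives
\[
|u^\top A'u|\le12\eta\sqrt\delta\,\beta+\lambda'\beta^2+\negl .
\]
Adding the two bounds completes the proof.
\end{proof}

\subsection{One Step of the Walk}

Let $r=\lceil\min\{\delta^{-1/2},\log N\}\rceil$.

\begin{lemma}\label{lem:step}
There is a number $K=\ell^{O(1)}$, depending only on $N$, such that the following holds for $\delta\le10^{-3}$ and $U\subseteq F$. From a short seed one can compute, in small space, a vector $x$ supported on $U$ with entries of size $2^{O(\ell^3)}$ and a set $B\subseteq U$, such that:
\begin{enumerate}
\item $x$ imitates an ideal vector $\bar x$ on $U$ with $\E\|\bar x\|^2\ge|U|/2$;
\item $|x_e|\le K$ for $e\notin B$, and $\|\A(x)\|_{B,2J}\le K\sqrt\delta$ with probability at least $1-N^{-1/2}$;
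\item $\Pr[e\in B]\le\xi^{20r}$ for every $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use $\Phi$ and $\Psi$ with $s=\lceil\delta^{-1/2}\rceil$, so that $s\delta\le2\sqrt\delta$. We split most of $U$ into $2^J$ sparse classes, sign each class, and add the results along a binary tree.

\emph{The classes.} Put $b=\sqrt{\delta/\log^3N}$, and call an entry of $\Psi$ \emph{large} if its absolute value is at least $b$. By \eqref{eq:filter}, each row and column has at most $b^{-2}$ large entries. For distinct $f,f'\in U$, define their \emph{conflict} as
\[
|\Pi_{ff'}|\,\rho_{f'}/\rho_f+\#\{e:\Psi_{ef}\text{ and }\Psi_{ef'}\text{ are both large}\}.
\]
The conflicts of a given $f$ total at most $2\Lambda+b^{-4}\le2^J\delta/100$.

Color $U$ with $2^J$ colors using a $\Xi^{-1}$-biased string. Discard $f$ if its conflicts with edges of its own color total at least $\delta$. Each $f$ is discarded with probability at most $1/50$. So with probability at least $4/5$, at most a tenth of $U$ is discarded.

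For a row $e$ and a color $j$, let $V_{ej}$ be the sum of $\Psi_{ef}^2$ over the non-large entries with $f$ of color $j$. Its terms are at most $b^2$ and, under independent colors, its mean is at most $2^{-J}\le b^2$. For $q'=\lceil3\log N\rceil$ this gives $\E V_{ej}^{q'}\le(q'b^2)^{q'}$. The bias changes this moment by at most $\Xi^{-1}$. Hence, with probability $1-o(1)$, all $V_{ej}\le2q'b^2$. By enumeration, fix a coloring with both properties.

Let $S$ be the set of retained edges of one color, and let $h$ be uniform signs on $S$. The Schur test gives $\|I_S\Pi I_S\|\le2\delta$, so $\|\A(h)\|\le2\delta$. Each row of $\Psi$ has at most one large entry in $S$, and that entry is at most $2\sqrt\delta$ in absolute value. By Khintchine's inequality and the bound on $V_{ej}$, the other entries contribute at most $\sqrt\delta$ to the $L^{2q'}$ norm of $\|\Psi h\|_\infty$. Therefore
\begin{equation}\label{eq:leaf}
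\E\Tr\A(\Phi h)^{2q'}\le N(5\sqrt\delta)^{2q'} .
\end{equation}

\emph{The generator.} Place the classes at the leaves of a complete binary tree of height $J$. For a node $\nu$, the ideal vector $\bar x_\nu$ is $\Phi h$, where $h$ is uniform signs on the classes below $\nu$. At the root, $\E\|\bar x\|^2\ge0.9|U|(1-s\delta)^2\ge|U|/2$.

Let $W=\log^2N$, and let $\psi$ be the triangle wave of amplitude $W$ that equals the identity on $[-W,W]$. Its Fourier coefficients have absolute sum $W$. At a leaf, draw $h$ from (G3) with error $\gamma=\Xi^{-3}$, and let $x_\nu=\psi(\Phi h)$ entrywise. Expanding in Fourier series shows that a monomial of degree at most $p$ in $x_\nu$ has expectation within $W^p\gamma$ of its value under uniform $h$. Under uniform $h$, removing $\psi$ changes this value by $2^{-\Omega(\log^4N)}$, by Hoeffding's inequality.

Internal nodes recycle seeds as in \cite{INW94}. A node's seed consists of a string $\alpha$ and a seed for a $\gamma$-biased string $\beta$ of the same length. The left child receives $\alpha$, the right child receives $\alpha\oplus\beta$, and $x_\nu$ is the sum of their vectors. The root's seed is short, and all entries are at most $2^JW$ in absolute value. By (G2), if the children's moments of degree at most $p$ have error $\gamma'$, the parent's have error at most $(2^{J+2}W)^{2p}(\gamma'+\gamma)$. So all these errors are at most $2^{O(J^2p)}\gamma\le\Xi^{-2}/2$. Thus every $x_\nu$ imitates $\bar x_\nu$. By (G2) again, each right child imitates its ideal vector given the seed of its left sibling. Let $x$ be the vector at the root.

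\emph{The exceptional set.} Let $q=\lceil20r\log(1/\xi)\rceil$ and $\theta=4\sqrt{\delta(1+q/s)}$. Note that $2k\le q\le p/2$. Call $e\in U$ \emph{heavy} for $\nu$ if $\|\A(x_\nu)^{2k}\one_e\|>\theta^{2k}$. By Jensen's inequality, a heavy edge has $\|\A(x_\nu)^q\one_e\|>\theta^q$. On the other hand, $\A(\bar x_\nu)$ has $\sigma^2\le\delta$ and $\kappa\le\delta/s$, so Lemma~\ref{lem:fock} gives $\E\|\A(\bar x_\nu)^q\one_e\|^2\le(\theta/2)^{2q}$. Hence $e$ is heavy for $\nu$ with probability at most $2\cdot4^{-q}$.

Similarly, $\bar x_e=h_e-(\Psi h)_e$ has $L^{2q}$ norm at most $K_0:=1+\sqrt{2qs\delta}$. So $\Pr[|x_e|>2K_0]\le2\cdot4^{-q}$.

Let $B_\nu$ be the set of edges that are heavy for $\nu$ or for one of its descendants. It depends only on the seed of $\nu$. Let $B$ be $B_{\mathrm{root}}$ together with the edges having $|x_e|>2K_0$. A union bound gives item 3. Since $r\le s$ and $s^2\delta\le4$, both $K_0$ and $\theta/\sqrt\delta$ are $O(\sqrt{\log(1/\xi)})=O(\ell^8)$.

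\emph{The norm.} Put $a=2J^2$, $\lambda_0=\sqrt{10a}\,\theta$ and $\lambda_{j+1}=(1+1/J)\lambda_j+13\sqrt\delta$. We claim that $\|\A(x_\nu)\|_{B_\nu,2j}\le\lambda_j$ for every node $\nu$ at height $j$, except with total probability $2^{J+1}/N$. For leaves this follows from \eqref{eq:leaf}, since $\lambda_0\ge10\sqrt\delta$. For an internal node, apply Lemma~\ref{lem:merge} with $\eta=1$ and $\lambda=\lambda'=\lambda_j$. The left child supplies $y$ and $B$, the right child supplies $x$, and $B'=B_\nu$. Condition 2 of that lemma holds by the definition of heavy edges. Finally, $\lambda_J=O(J\theta)=O(\ell^{11}\sqrt\delta)$, which proves item 2.
\end{proof}

\subsection{Completing the Proof of Theorem~\ref{thm:coloring}}

We may enlarge $K$ so that $K\ge k^6$. If $\delta^{-1/2}\ge K^2$, the steps below come from Lemma~\ref{lem:step}. If $\delta^{-1/2}<K^2$, replace $K$ by $K^2$ and use a simpler step: $x$ is a $\Xi^{-2}$-biased sign vector on $U$, and $B=\emptyset$. This step also satisfies items 1--3, because $\|\A(x)\|\le1\le K\sqrt\delta$.

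Put $\eta=1/K$ and $T=\lfloor K^2/10\rfloor$. Let
\[
\theta_t=10\sqrt\delta\,(1+\eta^2)^t\le20\sqrt\delta,\qquad f_t(Y)=\sum_{j=1}^{2k}(Y/\theta_t)^{2j}\qquad(0\le t\le T).
\]
Start from $y_0=0$ and $\cB_0=\emptyset$, and write $Y_t=\A(y_t)$. At time $t<T$, the active edges are
\[
U_t=\{e\in F:\ |y_t(e)|\le1\text{ and }f_t(Y_t)_{ee}\le\delta\}.
\]
Using a fresh seed, draw a step $(x_t,B_t)$ for $U_t$. Set $y_{t+1}=y_t+\eta x_t$ and $\cB_{t+1}=\cB_t\cup B_t$. The whole walk runs in small space from a short seed.

\begin{claim}\label{clm:potential}
$\E\Tr f_t(Y_t)\le t\eta^2\delta|F|$ for all $t\le T$.
\end{claim}

\begin{proof}
Condition on the past and drop the index $t$. Put $\nu=\delta|F|$ and $P_j=\Tr(Y/\theta)^{2j}$, and let $X=\A(\bar x)$ for the ideal step. Expand $\sum_j\E\Tr((Y+\eta X)/\theta)^{2j}$ in powers of $\eta$. The linear terms vanish.

Each quadratic term is a positive semidefinite form in $\bar x$, because $\Tr Y^{2j}$ is convex in $Y$. As $\E\bar x\bar x^\top\preceq I_U$, the quadratic terms total at most
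\[
\frac{\eta^2}{\theta^2}\sum_{e\in U}\sum_{j=1}^{2k}j\sum_{i+i'=2j-2}m_i(e)m_{i'}(e)
\le\frac{\eta^2}{\theta^2}\sum_{e\in U}\Big(\sum_{i=0}^{4k-2}|m_i(e)|\Big)\Big(\sum_{i=0}^{4k-2}(i+1)|m_i(e)|\Big),
\]
where $m_i(e)=(\Pi(Y/\theta)^i)_{ee}$. For odd $i$ we have $|m_i|\le(m_{i-1}+m_{i+1})/2$. So the first bracket is at most $4\delta$ for $e\in U$, and the second bracket sums over $e\in U$ to at most $2\nu+6\sum_jjP_j$. The quadratic terms thus contribute at most $0.24\,\eta^2(\nu+\sum_jjP_j)$.

We have $\E\|X\|_F^2\le\delta\nu$. Lemma~\ref{lem:fock}, with $\kappa\le\sigma^2\le\delta$, therefore gives $\E\Tr X^{2j}\le(12k\delta)^j\nu$ for $j\le2k$. By H\"older's inequality, the terms of order $l\ge3$ in the $j$th trace are at most $(14k^{3/2}\eta)^l(P_j+\nu)$ in absolute value. As $\eta\le k^{-6}$, they total $o(\eta^2)(\nu+\sum_jP_j)$.

Passing from $\theta_t$ to $\theta_{t+1}$ multiplies the $j$th trace by $(1+\eta^2)^{-2j}\le1-j\eta^2$. This gains $\eta^2\sum_jjP_j$ on the constant terms and does not increase the other bounds. So the expected increase of the potential is at most $\eta^2\nu/2$ for the ideal step, and at most $\eta^2\nu$ for the actual one.
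\end{proof}

\paragraph{Progress.}
Up to an error $O(1/\Xi)$, step $t$ increases $\E\|y_t\|^2$ by an amount between $\eta^2\E|U_t|/2$ and $\eta^2|F|$. In particular $\E\|y_t\|^2\le0.11|F|$. Together with Claim~\ref{clm:potential} and Markov's inequality, this gives $\E|U_t|\ge3|F|/4$. Hence
\begin{equation}\label{eq:progress}
\E\|y_T\|^2\ge|F|/30 .
\end{equation}
Also $|y_T(e)|\le2$ for all $e\notin\cB_T$.

\paragraph{The norm away from $\cB_T$.}
We show by induction that $\|Y_t\|_{\cB_t,2J+2t}\le\lambda_t$, where $\lambda_0=180\sqrt\delta$ and $\lambda_{t+1}=\lambda_t+\eta^2\sqrt\delta$. Condition on the past and apply Lemma~\ref{lem:merge} with $a=8$, $B=\cB_t$, $B'=\cB_{t+1}$ and $\lambda'=\sqrt\delta$. Condition 2 holds because $(Y_t^{4k})_{ee}\le\theta_t^{4k}$ on $U_t$. Condition 3 follows from item 2 of Lemma~\ref{lem:step}. The maximum in Lemma~\ref{lem:merge} is at most $144\eta^2\delta/\lambda_t\le0.8\,\eta^2\sqrt\delta$, which completes the induction. So, with probability $1-o(1)$,
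\begin{equation}\label{eq:walknorm}
\|Y_T\|_{\cB_T,i_0}\le181\sqrt\delta,\qquad i_0=2J+2T .
\end{equation}

\paragraph{Removing the exceptional set.}
Write $y=y_T$ and $\cB=\cB_T$. Let
\[
z=\frac1r\sum_{j=1}^r\one_{\cB[i_0+j]^c},\qquad \hat y=D_zy,
\]
so that $\|\hat y\|_\infty\le2$. We claim that, with probability $1-o(1)$, $\|\A(\hat y)\|\le C\sqrt\delta$.

If $\cB=\emptyset$, then $\hat y=y$ and this is \eqref{eq:walknorm}. If $r<\delta^{-1/2}$, then $r\ge\log N$, and item 3 shows that $\cB=\emptyset$ with probability $1-o(1)$. So assume $r\ge\delta^{-1/2}$. With $y'=I_{\cB^c}y$,
\[
\A(\hat y)=Y_TD_z-\Pi D_yI_{\cB}\Pi D_z+\Pi D_{y'}(D_z\Pi-\Pi D_z).
\]
By Lemma~\ref{lem:local}, the first term has norm at most $\|Y_T\|_{\cB,i_0}+\negl$, the second is negligible, and the third has norm at most $4/r+\negl$. This proves the claim. Rounding errors in the sets $\cB[i]$ change each $z_e$ by at most $1/r$, which is equally harmless.

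With the simpler step, $\hat y=y$ always. Otherwise $r\ge K^2\ge\max\{J,T\}$, so $z=1$ outside $\cB[5r]$. By \eqref{eq:measure} and item 3,
\[
\E\,|F\cap\cB[5r]|\le4\xi^{-10r}\cdot T\xi^{20r}\cdot16|F|\le\xi|F| .
\]
The entries of $y$ have size $2^{O(\ell^3)}$, so \eqref{eq:progress} gives $\E\|\hat y\|^2\ge|F|/40$ in both cases. As $\|\hat y\|^2\le4|F|$, we get $\|\hat y\|^2\ge|F|/80$ with probability at least $1/320$.

Some seed therefore satisfies both this bound and the norm bound. Output $x=\pm\hat y/5$, with the sign chosen so that $\sum_ex_e\le0$. The inequality $\sqrt{1+t}\le1+t/2-t^2/16$, valid for $|t|\le1/2$, finishes the proof. \qed

\section{Linear-Size Sparsifiers in Small Space}\label{sec:algorithm}

We now prove Theorem~\ref{thm:main} for connected graphs with polynomially bounded weights and $\eps\ge N^{-2}$. Appendix~\ref{app:weights} reduces the general case to this one. It suffices to achieve error $O(\eps)$ when $\eps$ is below a small constant.

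First apply Lemma~\ref{lem:crude} to all edges, with $\tau=n$ and $M=n\Gamma^3/\eps^2$. The error is at most $\eps$. Call the result $G_0$, and let $R_e$ denote effective resistance in $G_0$. For the current weights $w$, put
\[
\pi_e=w_eR_e,\qquad\Sigma(F)=\sum_{e\in F}\sqrt{\pi_e}.
\]
The errors below total $O(\eps)$, so the current Laplacian stays within a factor $1\pm1/2$ of that of $G_0$. Hence $\sum_e\pi_e\le2n$, and each edge has current leverage at most $2\pi_e$.

Suppose $\pi_e\le\delta$ on a set $F$, and let $c$ be the constant of Theorem~\ref{thm:coloring}. The operation $\mathsf{Round}(F,\delta)$ splits $F$ into the classes
\[
\delta(1+c)^{-i-1}<\pi_e\le\delta(1+c)^{-i}\qquad(i\ge0).
\]
It applies Theorem~\ref{thm:coloring} to each class, always in the same current graph, and then multiplies each weight by $1+x_e$. The errors form a geometric series with sum $O(\sqrt\delta)$. The quantity $\Sigma(F)$ is multiplied by at most $(1-c)\sqrt{1+c}\le1-c/2$.

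\begin{center}
\fbox{\parbox{0.9\textwidth}{
$\mathsf{LinearSparsify}(G_0,\eps)$
\begin{enumerate}
\item While $\Sigma(E)>n/\eps$: put $\delta=(4n/\Sigma(E))^2$ and call $\mathsf{Round}(\{e:\pi_e\le\delta\},\delta)$.
\item Let $F=E$, and let $t^*$ be the least integer with $(1-c/2)^{t^*}\le\Gamma^{-3}/2$. For $t=0,\dots,t^*$: put $\delta_t=\eps^2(1-c/4)^{2t}$, remove from $F$ the edges with $\pi_e>\delta_t$, and, if $t<t^*$, call $\mathsf{Round}(F,\delta_t)$. Edges removed from $F$ stay in the graph.
\item Apply Lemma~\ref{lem:crude} to $F$ with $\tau=n/\Gamma^3$ and $M=n/\eps^2$, and output the resulting graph.
\end{enumerate}
}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Cauchy--Schwarz, initially $\Sigma(E)\le2n\Gamma^{3/2}/\eps$. In a round of Step 1, the edges with $\pi_e>\delta$ contribute at most $2n/\sqrt\delta=\Sigma(E)/2$. So $\Sigma(E)$ is multiplied by at most $1-c/4$, and Step 1 ends after $O(\ell^2)$ rounds. The error of a round is $O(n/\Sigma(E))$. These bounds grow geometrically up to $O(\eps)$, so they total $O(\eps)$.

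Step 2 has $O(\ell^2)$ rounds and total error $O(\sum_t\sqrt{\delta_t})=O(\eps)$. At the start of round $t$ we have $\Sigma(F)\le(1-c/2)^tn/\eps$. The number of edges ever removed from $F$ is therefore at most
\[
\sum_{t\ge0}\frac{(1-c/2)^t\,n/\eps}{\sqrt{\delta_t}}=\frac n{\eps^2}\sum_{t\ge0}\Big(\frac{1-c/2}{1-c/4}\Big)^t=O(n/\eps^2).
\]
At the end of Step 2, the total leverage of $F$ is at most $2\sqrt{\delta_{t^*}}\,\Sigma(F)\le n/\Gamma^3$. So Step 3 has error at most $\eps$ and keeps at most $n/\eps^2$ edges of $F$. The output has $O(n/\eps^2)$ edges and error $O(\eps)$.

A round decreases a weight by a factor of at most $2$, and Lemma~\ref{lem:crude} decreases a surviving weight by a factor of at most $N$. The total weight is half the trace of the Laplacian, so it changes by at most a constant factor. Thus all weights remain polynomially bounded, and Theorem~\ref{thm:solver} applies throughout. The algorithm is a composition of $O(\ell^2)$ small-space maps, so it runs in small space.
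\end{proof}

\begin{thebibliography}{BKNPW26}\small
\bibitem[AGHP92]{AGHP92} N. Alon, O. Goldreich, J. H{\aa}stad and R. Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures Algorithms}, 1992.
\bibitem[BBvH23]{BBvH23} A. Bandeira, M. Boedihardjo and R. van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.}, 2023.
\bibitem[BJM23]{BJM23} N. Bansal, H. Jiang and R. Meka. Resolving matrix Spencer conjecture up to poly-logarithmic rank. \emph{STOC}, 2023.
\bibitem[BKNPW26]{BKNPW26} A. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti and R. Wang. Matrix concentration and equivalent operators on Fock spaces. arXiv:2610.01982.
\bibitem[BSS12]{BSS12} J. Batson, D. Spielman and N. Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 2012.
\bibitem[CRSW13]{CRSW13} L. E. Celis, O. Reingold, G. Segev and U. Wieder. Balls and bins: smaller hash families and faster evaluation. \emph{SIAM J. Comput.}, 2013.
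\bibitem[CW26]{CW26} K. Cheng and R. Wu. Matrix samplers and quantum-proof extractors: their correspondence and almost-optimal constructions. arXiv:2610.37122.
\bibitem[DMVZ20]{DMVZ20} D. Doron, J. Murtagh, S. Vadhan and D. Zuckerman. Spectral sparsification via bounded-independence sampling. arXiv:2002.11237.
\bibitem[GKM18]{GKM18} P. Gopalan, D. Kane and R. Meka. Pseudorandomness via the discrete Fourier transform. \emph{SIAM J. Comput.}, 2018.
\bibitem[GY20]{GY20} P. Gopalan and A. Yehudayoff. Concentration for limited independence via inequalities for the elementary symmetric polynomials. \emph{Theory Comput.}, 2020.
\bibitem[HAB02]{HAB02} W. Hesse, E. Allender and D. Barrington. Uniform constant-depth threshold circuits for division and iterated multiplication. \emph{J. Comput. System Sci.}, 2002.
\bibitem[INW94]{INW94} R. Impagliazzo, N. Nisan and A. Wigderson. Pseudorandomness for network algorithms. \emph{STOC}, 1994.
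\bibitem[JRT24]{JRT24} A. Jambulapati, V. Reis and K. Tian. Linear-sized sparsifiers via near-linear time discrepancy theory. \emph{SODA}, 2024.
\bibitem[JW21]{JW21} R. Jayaram and D. Woodruff. Perfect $L_p$ sampling in a data stream. \emph{SIAM J. Comput.}, 2021.
\bibitem[KMN11]{KMN11} D. Kane, R. Meka and J. Nelson. Almost optimal explicit Johnson--Lindenstrauss families. \emph{RANDOM}, 2011.
\bibitem[LWZ25]{LWZ25} L. C. Lau, R. Wang and H. Zhou. Spectral sparsification by deterministic discrepancy walk. \emph{SOSA}, 2025.
\bibitem[MPR26]{MPR26} C. Marcussen, E. Pyne and R. Rubinfeld. Graph spectral sparsification is in catalytic logspace. arXiv:2608.21594.
\bibitem[MRSV17]{MRSV17} J. Murtagh, O. Reingold, A. Sidford and S. Vadhan. Derandomization beyond connectivity: undirected Laplacian systems in nearly logarithmic space. \emph{FOCS}, 2017.
\bibitem[Ope26]{Ope26} OpenAI. Exact derandomization of logarithmic space: $\mathsf{L}=\mathsf{RL}=\mathsf{BPL}$. Preprint, 2026.
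\bibitem[Pis00]{Pis00} G. Pisier. An inequality for $p$-orthogonal sums in non-commutative $L_p$. \emph{Illinois J. Math.}, 2000.
\bibitem[PVZ26]{PVZ26} A. Putterman, S. Vadhan and V. Zaripov. Bounded-independence sampling of edges for combinatorial graph properties. arXiv:2603.25095.
\bibitem[Rei08]{Rei08} O. Reingold. Undirected connectivity in log-space. \emph{J. ACM}, 2008.
\bibitem[RR20]{RR20} V. Reis and T. Rothvoss. Linear size sparsifier and the geometry of the operator norm ball. \emph{SODA}, 2020.
\bibitem[SRS18]{SRS18} A. Schild, S. Rao and N. Srivastava. Localization of electrical flows. \emph{SODA}, 2018.
\bibitem[SS11]{SS11} D. Spielman and N. Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.}, 2011.
\bibitem[ST11]{ST11} D. Spielman and S.-H. Teng. Spectral sparsification of graphs. \emph{SIAM J. Comput.}, 2011.
\bibitem[WLZ26]{WLZ26} R. Wang, L. C. Lau and H. Zhou. Derandomizing matrix concentration inequalities from free probability. arXiv:2601.08111.
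\bibitem[XZ25]{XZ25} Z. Xun and D. Zuckerman. Near-optimal averaging samplers and matrix samplers. arXiv:2411.10870.
\end{thebibliography}

\appendix

\section{Proofs of the Moment Inequalities}\label{app:proofs}

\begin{proof}[Proof of Claim~\ref{clm:params}]
Expand $Y=\sum_b\chi_bA_b$ in an orthonormal basis $(\chi_b)$ of $L^2(\Omega)$. Then $\sigma^2=\|\sum_bA_b^2\|$, $v=\max_{\|g\|=1}\|\sum_bg_bA_b\|_F$, and
\begin{equation}\label{eq:kappa}
\kappa=\max\Big\{\Big|\sum_{b,b'}\langle A_bu_{b'},A_{b'}u_b\rangle\Big|:\ \sum_b\|u_b\|^2=1\Big\}.
\end{equation}
Two families with the same $\sum_bA_b\otimes A_b$ differ, after padding with zeros, by an orthogonal change of the index $b$. Such a change preserves all three numbers. Centering deletes the coefficient of the constant function, which cannot increase them.

By Cauchy--Schwarz, the sum in \eqref{eq:kappa} is at most $\sum_{b,b'}\|A_bu_{b'}\|^2\le\sigma^2$ in absolute value. It also equals $\sum_{i,j,l}Z_{ijl}Z_{ilj}$, where $Z_{ijl}=\sum_b(A_b)_{ij}(u_b)_l$. Since $\sum Z_{ijl}^2\le v^2$, we get $\kappa\le v^2$.
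\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fock}]
For each $i$, choose an orthonormal basis $(\chi_b)_{b\in\mathcal I_i}$ of the centered functions of $Y_i$, and write $Y_i=\sum_{b\in\mathcal I_i}\chi_bA_b$. The products with at most one factor from each $\mathcal I_i$ form an orthonormal basis of the functions of $(Y_1,Y_2,\dots)$. The \emph{degree} of such a product is its number of factors.

Let $\mathsf E_i$ average out $Y_i$, and let $\mathsf D_i=I-\mathsf E_i$. On vector-valued functions, multiplication by $S$ equals $\mathsf T+\mathsf T^*+\mathsf V$, where
\[
\mathsf T=\sum_iY_i\mathsf E_i,\qquad\mathsf V=\sum_i\mathsf D_iY_i\mathsf D_i .
\]
If $f$ has degree at most $q$, then $|\langle f,\mathsf Vf\rangle|\le R\sum_i\|\mathsf D_if\|^2\le qR\|f\|^2$. For random signs, $\mathsf V=0$.

Identify each $\chi_b$ with a formal variable $z_b$. Give polynomials the inner product in which the monomials $z^\gamma/\sqrt{\gamma!}$ are orthonormal, so that $\partial_b$ is adjoint to multiplication by $z_b$. Then $\mathsf Tf$ is obtained from $\sum_bz_bA_bf$ by deleting the monomials with two factors from the same $\mathcal I_i$. This deletion is an orthogonal projection. For $f$ homogeneous of degree $j$, the relation $\partial_bz_{b'}=z_{b'}\partial_b+[b=b']$ and \eqref{eq:kappa} give
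\[
\|\mathsf Tf\|^2\le\sum_b\|A_bf\|^2+\sum_{b,b'}\langle A_b\partial_{b'}f,A_{b'}\partial_bf\rangle\le\sigma^2\|f\|^2+\kappa\sum_b\|\partial_bf\|^2=(\sigma^2+j\kappa)\|f\|^2 .
\]
The operator $\mathsf T$ raises the degree by exactly one. So the compression of $S$ to functions of degree at most $q$ has norm at most $\gamma_q$. Since $u,Su,\dots,S^qu$ all have degree at most $q$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rosenthal}]
We compare $S^k$, where $S=\sum_iY_i$, with the sum $S^{(k)}$ of the products $Y_{i_1}\cdots Y_{i_k}$ over distinct indices. For scalars this idea appears in \cite{GY20}, and the expansion below follows \cite{Pis00}. Let $\hat\sigma^2=\|\sum_iY_i^2\|$.

The indicator that $i_1,\dots,i_k$ are distinct is the determinant of the matrix $([i_a=i_b])_{a,b}$. Hence $S^{(k)}=\sum_\pi\operatorname{sgn}(\pi)S_\pi$. Here $\pi$ ranges over the permutations of $[k]$, and $S_\pi$ sums the products whose indices are constant on the cycles of $\pi$.

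If $\pi$ moves $j$ points, then $\|S_\pi\|\le\hat\sigma^j\|S\|^{k-j}$. To see this, give each nontrivial cycle an auxiliary register $\R^s$. Represent its first position by $\sum_iY_i\otimes\one_i^\top$, its last by $\sum_iY_i\otimes\one_i$, and its other positions by $\sum_iY_i\otimes\one_i\one_i^\top$. Each of these operators has norm at most $\hat\sigma$. Represent each fixed point by $S$. The product of the $k$ operators is $S_\pi$.

At most $k^j$ permutations move exactly $j$ points, and none moves exactly one. So $\|S\|\ge2k\hat\sigma$ implies $\|S^{(k)}\|\ge\|S\|^k/2$. In all cases,
\[
\|S\|\le2k\hat\sigma+2\|S^{(k)}\|^{1/k}.
\]

Split the indices into $k$ groups uniformly at random, with group sums $S_1,\dots,S_k$. The average of $k^kS_1\cdots S_k$ over the splitting is $S^{(k)}$. For a fixed splitting, $\E\|S_1\cdots S_k\|_F^2\le n\sigma^{2k}$. This is clear under full independence, and each term involves at most $2k$ of the matrices. By convexity and Markov's inequality, with probability at least $1-nt^{-2k}$,
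\begin{equation}\label{eq:self}
\|S\|\le2k\hat\sigma+2kt\sigma .
\end{equation}

Now apply \eqref{eq:self} to $Z_i=Y_i^2-\E Y_i^2$. These matrices satisfy $\|\sum_i\E Z_i^2\|\le R^2\sigma^2$ and $\|\sum_iZ_i^2\|\le2R^2(\hat\sigma^2+\sigma^2)$. With probability at least $1-nt^{-2k}$ we obtain
\[
\hat\sigma^2\le\sigma^2+3kR(\hat\sigma+\sigma)+2ktR\sigma,
\]
and hence $\hat\sigma\le C(kR+t\sigma)$. Substituting this in \eqref{eq:self} proves the lemma.
\end{proof}

\section{Arbitrary Weights}\label{app:weights}

We separate the scales of the weights by contraction, following \cite{ST11}. The input is a simple graph with $m\le N$ edges and $n\le N$ vertices. If $\eps\le1/n$, the graph itself is a valid output, so assume $\eps>1/N$.

Let $K$ be the least power of two that is at least $N^{10}$, and let $E_i=\{e:K^i\le w_e<K^{i+1}\}$. For each nonempty $E_i$, form a multigraph $G_i$ from $E_i$ by contracting the connected components of $E_{\ge i+2}$ and deleting loops. This can be done in logspace \cite{Rei08,HAB02}. Rescale each nontrivial component of $G_i$, round its weights to $O(\log N)$ significant bits, and sparsify it by Section~\ref{sec:algorithm} with error $\eps/2$ in total. Call the result $H_i$, and let $H$ be the union of the $H_i$, viewed as reweighted edges of $G$.

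Let $\operatorname{rk}$ denote the size of a spanning forest. Then $\operatorname{rk}(G_i)\le\operatorname{rk}(E_{\ge i})-\operatorname{rk}(E_{\ge i+2})$. These numbers sum to at most $2n$, so $H$ has $O(n/\eps^2)$ edges.

Fix $u\in\R^n$ with $u^\top L_Gu=1$. Define $u_i$ by giving each contracted component the value of $u$ at one of its vertices. Cauchy--Schwarz along a path gives $\|u-u_i\|_\infty\le\sqrt{n/K^{i+2}}$. In both $G$ and $H$, the edges of $E_i$ have total weight at most $2mK^{i+1}$, since the trace of a Laplacian is twice the total weight. So on those edges $u-u_i$ has energy at most $8mn/K$. Summing over the at most $m$ nonempty classes and using the triangle inequality,
\[
\Big|\sqrt{u^\top L_Hu}-\Big(\sum_iu_i^\top L_{H_i}u_i\Big)^{1/2}\Big|\le\sqrt{8m^2n/K}\le3N^{-3}.
\]
The same bound holds with $G$ and $G_i$ in place of $H$ and $H_i$. The two sums over $i$ are within a factor $1\pm\eps/2$ of each other, so $u^\top L_Hu\in[1-\eps,1+\eps]$. Vectors in the kernel of $L_G$ are also in the kernel of $L_H$, because $H$ is a subgraph of $G$. This completes the proof of Theorem~\ref{thm:main} for arbitrary weights. \qed

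\end{document}
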